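\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[A sharp uncertainty principle on compact groups]{A sharp uncertainty principle\\ on compact connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a homogeneous space of a compact connected group, with invariant probability measure $\mu$, and let $V$ be an invariant space of functions on $X$ of dimension $M$. We prove that
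\[
\int_F |f|^2\,d\mu \,\ge\, \mu(F)^{CM}\int_X |f|^2\,d\mu
\]
for all $f\in V$ and all measurable $F\subset X$, where $C$ is a universal constant. This extends Nazarov's inequalities for the circle to all compact connected groups, and gives an explicit annihilation constant for arbitrary sets and arbitrary finite spectra. We also treat $L_q$-norms with $q<2$ and non-transitive actions. On $SU(2)$, equality occurs with $C=1$ for every $M$ and every value of $\mu(F)$. The proof sorts the orbits of a circle subgroup by the proportion that lies outside $F$, and bounds the number of relevant frequencies in each class by a trace.
\end{abstract}

\maketitle

\section{Introduction and main results}

How much of a function can be hidden in a small set if its spectrum is small as well? This is one of the basic forms of the \emph{uncertainty principle}, see \cite{FS,HJ} for general accounts. On $\R^d$, Benedicks \cite{Be} and Amrein and Berthier \cite{AB} showed that a nonzero function and its Fourier transform cannot both be supported on sets of finite measure. Nazarov \cite{Na1} made this quantitative on the line, with a constant that is exponential in the product of the two measures, and Jaming \cite{Ja} extended the estimate to $\R^d$. Here we are interested in the same question on compact groups and their homogeneous spaces, such as spheres and Grassmannians. Further literature is discussed in Section~\ref{sec:remarks}.

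Let $G$ be a compact group, let $X=G/H$ for a closed subgroup $H$, and let $\mu$ be the invariant probability measure on $X$. A space $V$ of continuous complex-valued functions on $X$ is called \emph{invariant} if $x\mapsto f(gx)$ belongs to $V$ for all $f\in V$ and $g\in G$. Its dimension $M$ measures the size of the spectrum. For instance, $V$ may be the span of any $M$ characters of a torus, or the sum of any finite collection of spaces of spherical harmonics. The task is to bound the \emph{annihilation constant}
\[
a(E,V)\,:=\,\sup_{f\in V\setminus\{0\}}\ \frac{\int_X|f|^2\,d\mu}{\int_{X\setminus E}|f|^2\,d\mu}
\]
of a measurable set $E\subset X$ in terms of $\mu(E)$ and $M$ only.

Every $f\in V$ satisfies $\norm{f}_\infty^2\le M\norm{f}_2^2$, and therefore
\begin{equation}\label{eq:trivial}
a(E,V)\,\le\,\frac{1}{1-M\mu(E)}\qquad\text{if}\quad M\mu(E)<1.
\end{equation}
This threshold appears in the uncertainty principles of Donoho--Stark type for compact groups and manifolds, see \cite{AR,IMW,Ku,PS}. Above the threshold, the constant may be infinite if $G$ is not connected. If $G$ is connected, it is finite whenever $\mu(E)<1$, see \cite{Ho}, but this qualitative statement gives no bound.

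For the circle $\T=\R/\Z$, the problem was solved by Nazarov \cite{Na1,Na2}. His inequalities, which we recall in Lemma~\ref{lem:nazarov}, give
\begin{equation}\label{eq:circle}
a(E,V)\,\le\,\big(1-\mu(E)\big)^{-CM}
\end{equation}
with a universal constant $C$. For non-abelian groups, we are not aware of any estimate beyond the range of \eqref{eq:trivial} that depends only on $\mu(E)$ and $M$. We show that \eqref{eq:circle} holds on every compact connected group, with a constant that does not depend on the group or on its dimension.

\begin{theorem}\label{thm:main}
There is a universal constant $C\ge1$ with the following property. Let $X$ be a homogeneous space of a compact connected group and let $V\subset C(X)$ be an invariant space of dimension $M\in\mathbb N$. Then, for all $0<q\le2$, all $f\in V$ and all measurable $F\subset X$, we have
\[
\int_F|f|^q\,d\mu\,\ge\,\mu(F)^{CM}\int_X|f|^q\,d\mu .
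\]
\end{theorem}

In particular,
\[
a(E,V)\,\le\,e^{2C\,M\mu(E)}\qquad\text{whenever}\quad\mu(E)\le1/2 .
\]
Only the value of $C$ can be improved in Theorem~\ref{thm:main}. On $SU(2)$ there is equality with $C=1$, for every $M$ and every value of $\mu(F)$, see Example~\ref{ex:su2}.

The proof uses Nazarov's inequalities on the orbits of circle subgroups. A direct application loses too much, because a small set can occupy a large part of the orbits that meet it, while the restriction of $f$ to an orbit may still have $M$ frequencies. The new ingredient is that these two effects compensate each other. The orbits on which $E$ has density about $\rho$ form a set of measure $O(\mu(E)/\rho)$, and only $O(M\mu(E)/\rho)$ frequencies can be concentrated on such a set. Treating the orbits in order of increasing density, we obtain a total exponent of order $M\mu(E)$, see Proposition~\ref{prop:removal}.

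Theorem~\ref{thm:main} yields an uncertainty principle for arbitrary square-integrable functions and a small ball estimate.

\begin{corollary}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, let $P$ be the orthogonal projection of $L_2(\mu)$ onto $V$.
\begin{enumerate}
\item[(i)] For all $f\in L_2(\mu)$ and all $F\subset X$ of positive measure,
\[
\norm{f}_2^2\,\le\,3\,\mu(F)^{-CM}\bigg(\int_F|f|^2\,d\mu+\norm{f-Pf}_2^2\bigg).
\]
\item[(ii)] For all $f\in V\setminus\{0\}$ and $0<s<1$,
\[
\mu\big(\{|f|\le s\norm{f}_2\}\big)\,\le\,s^{2/(CM)} .
\]
\end{enumerate}
\end{corollary}

If $X=G$ and $V$ is spanned by the matrix coefficients of a finite set $\Sigma$ of irreducible representations, then $M=\sum_{\pi\in\Sigma}d_\pi^2$ is the Plancherel measure of $\Sigma$, and $\norm{f-Pf}_2$ is the norm of the Fourier transform of $f$ outside $\Sigma$. Part (i) is thus the analogue for compact groups of the inequality of Amrein, Berthier and Nazarov.

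We now turn to actions that need not be transitive, and to spaces of possibly infinite dimension.

\medskip

\noindent\textbf{Assumption A.} A compact connected Lie group $G$ acts continuously on a locally compact separable metric space $X$ and preserves a Radon measure $\mu$. Moreover, $V$ is a closed invariant subspace of $L_2(\mu)$ that consists of continuous functions and on which all point evaluations are bounded.

\medskip

In this setting, we put
\[
K(x):=\sup_{f\in V,\ \norm{f}_2\le1}|f(x)|^2
\qquad\text{and}\qquad
\tau(E):=\int_E K\,d\mu .
\]
The number $\tau(E)$ takes the role of $M\mu(E)$. We also write
\[
d_E(x):=\int_G\mathbf 1_E(gx)\,dg
\]
for the density of $E$ on the orbit of $x$, where $dg$ is the normalized Haar measure.

\begin{theorem}\label{thm:general}
There is a universal constant $C_0$ such that the following holds under Assumption~A. If $E\subset X$ is a Borel set with $\tau(E)<\infty$ and $d_E\le1/4$ on $X$, then
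\[
\int_X|f|^2\,d\mu\,\le\,e^{C_0\,\tau(E)}\int_{X\setminus E}|f|^2\,d\mu
\qquad\text{for all } f\in V .
\]
\end{theorem}

Neither the connectedness of $G$ nor the bound on $d_E$ can be omitted, see Example~\ref{ex:hyp}.

\subsection{Remarks and related literature}\label{sec:remarks}

We collect some comments on the results and on the origin of the tools.

\begin{remark}[Concentration operators]
The quantity $\tau(E)$ is the trace of the operator $f\mapsto P(\mathbf 1_Ef)$ on $V$. Hence, Theorem~\ref{thm:general} says that the largest eigenvalue $\lambda_1$ of this operator satisfies
\[
\lambda_1\,\le\,1-e^{-C_0\,\tau(E)} .
\]
The obvious bound $\lambda_1\le\tau(E)$, which is \eqref{eq:trivial} in the transitive case, is void as soon as the trace exceeds one.
\end{remark}

\begin{remark}[Restriction to circles]
On a torus, there are closed one-parameter subgroups that are arbitrarily well equidistributed, and the problem can be reduced to the circle; see also \cite{FM} for a multivariate Tur\'an lemma. A non-abelian group has no such subgroups. To see what is lost by restriction, consider the spherical harmonics of degree $n$ on $S^2$ and a cap $E$ of small measure $\delta$. A great circle may meet the cap in a proportion of order $\sqrt\delta$. Nazarov's inequality on great circles then gives an exponent of order $n\sqrt\delta$, whereas Theorem~\ref{thm:main} gives $n\delta$.
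\end{remark}

\begin{remark}[Band-limited functions]
Spectral inequalities of Logvinenko--Sereda type control the annihilation constant by the largest frequency that occurs in $V$ and by the geometry of $X$ and $E$, see \cite{DV} for spheres and \cite{BP} for related results on compact Lie groups. Theorem~\ref{thm:main} involves none of these data. The two kinds of bounds are not comparable in general.
\end{remark}

\begin{remark}[Coherent states]
Let $\pi$ be an irreducible unitary representation of dimension $M$ of a compact connected group $G$, and let $v,w$ be unit vectors. For fixed $w$, the functions $g\mapsto\langle v,\pi(g)w\rangle$ form an invariant space of dimension $M$. By Theorem~\ref{thm:main} and Schur orthogonality,
\[
M\int_F|\langle v,\pi(g)w\rangle|^2\,dg\,\ge\,\mu(F)^{CM}.
\]
For Bloch coherent states on $SU(2)$, the sharp inequality is known \cite{Fr,KNOT}. Its proof relies on subharmonicity and on the isoperimetric inequality. Our bound has the same form and holds for every group and every window $w$.
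\end{remark}

\begin{remark}[Origin of the tools]
The idea of playing translates of a set against a bound on the number of orthonormal functions concentrated on it goes back to Amrein and Berthier \cite{AB}. Spreading smallness from a set to a larger one in successive steps is the method used for Zygmund's theorem in \cite{Na1}, see also \cite{NNS}. The passage from $L_2$ to $L_q$ is standard, compare \cite{Na1,Ja}. The only deep results that we use are the two inequalities in Lemma~\ref{lem:nazarov}.
\end{remark}

\begin{remark}[The exponent for a fixed group]
Theorem~\ref{thm:main} is sharp among bounds that hold for all groups. For a fixed semisimple group of higher rank, a smaller power of $M\mu(E)$ may be possible if the constant is allowed to depend on the group. We have not determined this power. Likewise, we do not address the expected exponent $1/d$ in $\R^d$ that is discussed in \cite{Ja}.
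\end{remark}

\subsection{Outline}

Section~\ref{sec:setting} contains Nazarov's inequalities and some elementary facts on invariant spaces. In Section~\ref{sec:circle}, we find a circle subgroup whose orbits are not filled by a given set. Section~\ref{sec:removal} is the core of the paper and leads to the proof of Theorem~\ref{thm:general}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}, and examples are given in Section~\ref{sec:ex}.

\section{Invariant spaces and circle actions}\label{sec:setting}

We write $|B|$ for the Lebesgue measure of a subset of $\R$ or of $\T=\R/\Z$. A \emph{trigonometric polynomial of order at most $k$} is a function
\[
p(t)=\sum_{j=1}^kc_j\,e^{2\pi i m_jt},\qquad c_j\in\C,\quad m_j\in\Z .
\]
There is no restriction on the size of the frequencies $m_j$.

\begin{lemma}[Nazarov]\label{lem:nazarov}
There is a universal constant $A\ge1$ such that every trigonometric polynomial $p$ of order at most $k$ has the following properties.
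\begin{enumerate}
\item[(a)] If $B\subset\T$ is measurable and $|B|\le2/3$, then
\[
\int_\T|p|^2\,\le\,e^{Ak|B|}\int_{\T\setminus B}|p|^2 .
\]
\item[(b)] If $I\subset\R$ is an interval and $S\subset I$ has positive measure, then
\[
\sup_I|p|\,\le\,\bigg(\frac{A|I|}{|S|}\bigg)^{k-1}\sup_S|p| .
\]
\end{enumerate}
\end{lemma}

Part (a) is the $L_2$ case of the Tur\'an lemma for sets of measure at least $1/3$ from \cite{Na2}. Part (b) is the Tur\'an--Nazarov inequality from \cite{Na1}. We need the following consequence of (b):
\begin{equation}\label{eq:local}
\int_I|p|^2\,\le\,(8A)^{2k}\int_S|p|^2\qquad\text{if}\quad S\subset I,\ \ |S|\ge|I|/4 .
\end{equation}
Indeed, by Markov's inequality, we have $|p|^2\le2|S|^{-1}\int_S|p|^2$ on a subset of $S$ of measure at least $|I|/8$. Applying (b) to this subset and integrating over $I$, we obtain \eqref{eq:local} with the constant $8(8A)^{2k-2}$.

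Suppose now that Assumption~A holds and that $V$ is finite-dimensional. We have $K=\sum_j|\varphi_j|^2$ for every orthonormal basis $(\varphi_j)$ of $V$. The function $K$ is continuous and invariant, and so $\tau$ is a finite invariant measure on $X$. By the definition of $K$,
\begin{equation}\label{eq:trace}
\int_J|f|^2\,d\mu\,\le\,\tau(J)\,\norm{f}_2^2
\qquad\text{for all } f\in V \text{ and all Borel sets } J .
\end{equation}

By a \emph{circle} in $G$ we mean a continuous homomorphism $\theta\colon\T\to G$, not necessarily injective. A set $N\subset X$ is $\theta$-\emph{invariant} if $\theta(t)N=N$ for all $t$. Given a circle and a Borel set $E$, we put
\begin{equation}\label{eq:u}
u(x):=\big|\{t\in\T\colon\theta(t)x\in E\}\big| .
\end{equation}
The level sets of $u$ are $\theta$-invariant. If $\nu$ is a finite invariant measure and $N$ is a $\theta$-invariant Borel set, then Fubini's theorem gives
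\begin{equation}\label{eq:fubini}
\nu(E\cap N)=\int_Nu\,d\nu .
\end{equation}

A circle acts unitarily on $V$. Thus, $V$ is the orthogonal sum of the weight spaces
\[
V_m:=\big\{f\in V\colon f(\theta(t)x)=e^{2\pi imt}f(x)\text{ for all }t\in\T,\ x\in X\big\},\qquad m\in\Z .
\]
These spaces are also mutually orthogonal in $L_2(N,\mu)$ for every $\theta$-invariant Borel set $N$, since the circle acts unitarily on $L_2(N,\mu)$ as well. If $f$ has at most $k$ nonzero components in this decomposition, then $t\mapsto f(\theta(t)x)$ is a trigonometric polynomial of order at most $k$ for every $x\in X$.

\section{Choice of a circle}\label{sec:circle}

The connectedness of the group enters through the next lemma. It shows that a fixed proportion of $E$ lies on orbits of a circle that are not almost contained in $E$.

\begin{lemma}\label{lem:circle}
Let $G$ and $X$ be as in Assumption~A, let $\nu$ be a finite invariant Borel measure on $X$, and let $0<\gamma<\gamma'$. If $E$ is a Borel set with $d_E\le\gamma$, then there is a circle $\theta$ such that the function $u$ from \eqref{eq:u} satisfies
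\[
\nu\big(E\cap\{u>\rho\}\big)\,\le\,\frac{\rho}{2\rho-1}\,\gamma'\,\nu(E)
\qquad\text{for all }\ \frac12<\rho<1 .
\]
\end{lemma}

\begin{proof}
We may assume that $\nu(E)>0$. The function
\[
\psi(g):=\int_X\mathbf 1_E(x)\,\mathbf 1_E(gx)\,d\nu(x)
\]
is continuous on $G$, because the action of $G$ on $L_2(\nu)$ is strongly continuous. Its mean is $\int_Ed_E\,d\nu\le\gamma\,\nu(E)$. Hence, the open set $\{\psi<\gamma'\nu(E)\}$ is not empty.

Every element of $G$ lies in a maximal torus. The elements of finite order are dense in a torus, and each of them lies on a circle. We can therefore choose a circle $\theta$ and $t_0\in\T$ with $\psi(\theta(t_0))<\gamma'\nu(E)$.

For $x\in X$, the set $B_x=\{t\colon\theta(t)x\in E\}$ has measure $u(x)$, so that $B_x\cap(B_x-t_0)$ has measure at least $2u(x)-1$. Integration over $x$ yields
\[
\int_X(2u-1)_+\,d\nu\,\le\,\psi(\theta(t_0))\,\le\,\gamma'\nu(E).
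\]
On the set $\{u>\rho\}$, we have $u\le\frac{\rho}{2\rho-1}(2u-1)$. The statement now follows from \eqref{eq:fubini}.
\end{proof}

\section{Removal of the sparse orbits}\label{sec:removal}

In this section, we show that $f$ can be controlled on all orbits of a circle on which $E$ has density at most $2/3$. The cost depends only on $\tau(E)$, regardless of how the density varies from orbit to orbit.

\begin{prop}\label{prop:removal}
Let Assumption~A hold with $\dim V<\infty$. Let $E$ be a Borel set, let $\theta$ be a circle, and put $E_0:=E\cap\{u>2/3\}$ with $u$ from \eqref{eq:u}. Then, for all $f\in V$,
\[
\int_{X\setminus E_0}|f|^2\,d\mu\,\le\,e^{(96A+16)\,\tau(E)}\int_{X\setminus E}|f|^2\,d\mu .
\]
\end{prop}

\subsection{Reduction of the number of frequencies}

We first split $f$ into a part with few frequencies and a part that is controlled by the values of $f$ outside a given invariant set.

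\begin{lemma}\label{lem:split}
Let $N$ be a $\theta$-invariant Borel set. Every $f\in V$ can be written as $f=f_1+f_2$ with $f_1,f_2\in V$, where $f_1$ has at most $2\tau(N)$ nonzero weight components and
\[
\norm{f_2}_2^2\,\le\,2\int_{X\setminus N}|f|^2\,d\mu .
\]
\end{lemma}

\begin{proof}
Write $f=\sum_mh_m$ with $h_m\in V_m$, and let
\[
\Lambda:=\bigg\{m\in\Z\colon\int_N|h_m|^2\,d\mu>\frac12\norm{h_m}_2^2\bigg\}.
\]
The functions $h_m/\norm{h_m}_2$ with $m\in\Lambda$ are orthonormal in $V$, so the sum of their squared moduli is at most $K$. Integrating over $N$, we get $\#\Lambda\le2\tau(N)$. We put $f_1:=\sum_{m\in\Lambda}h_m$ and $f_2:=f-f_1$. Since the weight spaces are orthogonal both on $X$ and on $X\setminus N$, we have
\[
\norm{f_2}_2^2=\sum_{m\notin\Lambda}\norm{h_m}_2^2
\le2\sum_{m\in\Z}\int_{X\setminus N}|h_m|^2\,d\mu
=2\int_{X\setminus N}|f|^2\,d\mu .\qedhere
\]
\end{proof}

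\subsection{Removal of one layer}

We fix $f\in V$. For $j\ge0$, let
\[
\rho_j:=\frac23\,2^{-j},\qquad N_j:=\{u>\rho_j\},\qquad E_j:=E\cap N_j,
\]
and put
\[
\Phi_j:=\int_{X\setminus E_j}|f|^2\,d\mu,\qquad s_j:=\rho_j\,\tau(N_j).
\]
We claim that
\begin{equation}\label{eq:layer}
\Phi_{j-1}\,\le\,e^{(48A+8)s_j}\,\Phi_j\qquad\text{for all }j\ge1 .
\end{equation}

Consider the layer $L:=N_j\setminus N_{j-1}=\{\rho_j<u\le2\rho_j\}$ and the set $J:=E\cap L$. Then
\begin{equation}\label{eq:diff}
\Phi_{j-1}=\Phi_j+\int_J|f|^2\,d\mu .
\end{equation}
We write $f=f_1+f_2$ as in Lemma~\ref{lem:split} with $N=N_j$. As $X\setminus N_j\subset X\setminus E_j$, we have
\begin{equation}\label{eq:f2}
\norm{f_2}_2^2\le2\Phi_j .
\end{equation}

The function $f_2$ is estimated by the trace. By \eqref{eq:fubini}, we have $\tau(J)=\int_Lu\,d\tau\le2s_j$. Together with \eqref{eq:trace} and \eqref{eq:f2}, this gives
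\begin{equation}\label{eq:light}
\int_J|f_2|^2\,d\mu\,\le\,4s_j\,\Phi_j .
\end{equation}

The function $f_1$ is estimated orbit by orbit. For $x\in L$, the trigonometric polynomial $p(t)=f_1(\theta(t)x)$ has order at most $2\tau(N_j)$, and the set $B_x=\{t\colon\theta(t)x\in E\}$ has measure $u(x)\le2\rho_j\le2/3$. By Lemma~\ref{lem:nazarov}(a),
\[
\int_{B_x}|p|^2\,\le\,\big(e^{4As_j}-1\big)\int_{\T\setminus B_x}|p|^2 .
\]
We integrate this inequality over $x\in L$. Since $L$ is $\theta$-invariant and $\mu$ is invariant, the result is
\[
\int_J|f_1|^2\,d\mu\,\le\,\big(e^{4As_j}-1\big)\int_{L\setminus E}|f_1|^2\,d\mu .
\]
Moreover, $L\setminus E\subset X\setminus E_j$ and $|f_1|^2\le2|f|^2+2|f_2|^2$. By \eqref{eq:f2}, the last integral is at most $6\Phi_j$, and hence
\begin{equation}\label{eq:heavy}
\int_J|f_1|^2\,d\mu\,\le\,6\big(e^{4As_j}-1\big)\Phi_j .
\end{equation}

Inserting \eqref{eq:light} and \eqref{eq:heavy} into \eqref{eq:diff}, we arrive at
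\[
\Phi_{j-1}\,\le\,\Big(1+12\big(e^{4As_j}-1\big)+8s_j\Big)\Phi_j .
\]
Bernoulli's inequality shows that the factor on the right is at most
\[
e^{48As_j}+8s_j\,\le\,e^{(48A+8)s_j},
\]
which proves \eqref{eq:layer}. Note that this factor tends to one as $s_j\to0$. This matters, because there are infinitely many layers.

\subsection{Summation over the layers}

We have the pointwise bound
\[
\sum_{j\ge1}\rho_j\mathbf 1_{\{u>\rho_j\}}\,\le\,2u .
\]
Integrating it with respect to $\tau$ and using \eqref{eq:fubini}, we obtain
\[
\sum_{j\ge1}s_j\,\le\,2\int_Xu\,d\tau\,=\,2\tau(E).
\]
Therefore, \eqref{eq:layer} implies that $\Phi_0\le e^{(96A+16)\tau(E)}\Phi_j$ for every $j$.

The sets $E_j$ increase to $E\cap\{u>0\}$. By \eqref{eq:fubini}, we have $\tau(E\cap\{u=0\})=0$, and by \eqref{eq:trace}, the integral of $|f|^2$ over $E\cap\{u=0\}$ vanishes. Thus, $\Phi_j$ converges to $\int_{X\setminus E}|f|^2\,d\mu$. This proves Proposition~\ref{prop:removal}. \qed

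\subsection{Proof of Theorem~\ref{thm:general}}

Assume first that $V$ is finite-dimensional. We apply Lemma~\ref{lem:circle} with $\nu=\tau$, $\gamma=1/4$, $\gamma'=1/3$ and $\rho=2/3$. For the resulting circle, the set $E_0$ from Proposition~\ref{prop:removal} satisfies
\[
\tau(E_0)\,\le\,\frac23\,\tau(E).
\]
Since $E_0\subset E$, we also have $d_{E_0}\le1/4$. We can thus repeat the argument, with a new circle in each step. This produces Borel sets $E=E^{(0)}\supset E^{(1)}\supset\cdots$ with $\tau(E^{(n)})\le(2/3)^n\tau(E)$ and
\[
\int_{X\setminus E^{(n+1)}}|f|^2\,d\mu\,\le\,e^{(96A+16)\,\tau(E^{(n)})}\int_{X\setminus E^{(n)}}|f|^2\,d\mu .
\]
The sum of all $\tau(E^{(n)})$ is at most $3\tau(E)$, and $\int_{E^{(n)}}|f|^2\,d\mu$ tends to zero by \eqref{eq:trace}. We obtain the statement with
\[
C_0:=288A+48 .
\]

In the general case, the Peter--Weyl theorem shows that the union of the finite-dimensional invariant subspaces $V'\subset V$ is dense in $V$. The function $K$ that belongs to $V'$ is bounded by the one that belongs to $V$. Hence, the inequality holds with the constant $e^{C_0\tau(E)}$ on a dense subset of $V$, and it extends to $V$ by continuity. \qed

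\section{Proof of the main theorem}\label{sec:proof}

We first prove Theorem~\ref{thm:main} for $q=2$. For $f\in V$ and $0\le a\le1$, let
\[
\omega(a):=\int_0^a\big(|f|^2\big)_*(s)\,ds,
\]
where $(|f|^2)_*$ is the non-decreasing rearrangement of $|f|^2$ on $(0,1)$. The function $\omega$ is non-decreasing and depends only on the distribution of $|f|$. The integral of $|f|^2$ over a set of measure $a$ is at least $\omega(a)$, and on a space without atoms, this value is attained. It is therefore enough to find a universal constant $C_1\ge1$ such that
\begin{equation}\label{eq:goal}
\omega(a)\,\ge\,a^{C_1M}\norm{f}_2^2\qquad\text{for }0<a\le1 .
\end{equation}

\subsection{Reduction to Lie groups}

Fix $x_0\in X$. The map $g\mapsto gx_0$ sends the Haar measure of $G$ to $\mu$. The image $G'$ of $G$ under its unitary representation on $V$ is a compact connected Lie group, and for each $f\in V$, the value $f(gx_0)$ depends only on the image of $g$ in $G'$. In this way, $V$ becomes a left-invariant space of dimension $M$ on $G'$, and the distribution of $f$ does not change.

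If $G'$ is trivial, then $f$ is constant and \eqref{eq:goal} is clear. We may thus assume that $X=G$ is a non-trivial compact connected Lie group. In particular, $\mu$ has no atoms and Assumption~A holds. The invariant function $K$ is constant, and its integral is $M$. Consequently,
\[
\tau(E)=M\mu(E)\qquad\text{and}\qquad d_E\equiv\mu(E).
\]

\subsection{Sets of large measure}

For $a\ge3/4$, we apply Theorem~\ref{thm:general} to the complement of a set of measure $a$ on which $\omega(a)$ is attained. Since $1-a\le\log(1/a)$, this yields
\begin{equation}\label{eq:large}
\omega(a)\,\ge\,e^{-C_0M(1-a)}\norm{f}_2^2\,\ge\,a^{C_0M}\norm{f}_2^2 .
\end{equation}

\subsection{Sets of small measure}

For smaller sets, we increase the measure by a constant factor at a cost that is exponential in $M$.

\begin{lemma}\label{lem:growth}
For $0<a\le3/4$, we have
\[
\omega\Big(\frac{241}{240}\,a\Big)\,\le\,(8A)^{2M}\,\omega(a).
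\]
\end{lemma}

\begin{proof}
Let $F$ be a Borel set with $\mu(F)=a$ and $\int_F|f|^2\,d\mu=\omega(a)$. We apply Lemma~\ref{lem:circle} to $F$ with $\nu=\mu$, $\gamma=3/4$, $\gamma'=7/8$ and $\rho=15/16$. Let $\theta$ be the resulting circle, and put
\[
F_x:=\{t\in[0,1)\colon\theta(t)x\in F\},\qquad Y:=\{x\in X\colon|F_x|\le15/16\}.
\]
The lemma gives $\mu(F\setminus Y)\le15a/16$. By \eqref{eq:fubini}, this means that
\begin{equation}\label{eq:Y}
\int_Y|F_x|\,d\mu(x)\,\ge\,\frac a{16} .
\end{equation}

Let $x\in Y$. We call a dyadic interval $I\subset[0,1)$ \emph{dense} if $|F_x\cap I|>\frac{15}{16}|I|$. The interval $[0,1)$ is not dense. By Lebesgue's density theorem, the maximal dense intervals cover $F_x$ up to a null set. If $I$ is the dyadic parent of a maximal dense interval, then
\[
\frac{15}{32}\,|I|\,<\,|F_x\cap I|\,\le\,\frac{15}{16}\,|I| .
\]
Let $F_x'$ be the union of these parents. It is the disjoint union of the maximal ones among them, and it covers $F_x$ up to a null set. Summing the upper bound over the maximal parents, we get
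\begin{equation}\label{eq:gain}
|F_x'|\,\ge\,\frac{16}{15}\,|F_x| .
\end{equation}
By the lower bound, we can apply \eqref{eq:local} on each maximal parent to the polynomial $t\mapsto f(\theta(t)x)$, which has order at most $M$. Hence,
\begin{equation}\label{eq:cost}
\int_{F_x'}|f(\theta(t)x)|^2\,dt\,\le\,(8A)^{2M}\int_{F_x}|f(\theta(t)x)|^2\,dt .
\end{equation}
For $x\notin Y$, we put $F_x':=F_x$, so that \eqref{eq:cost} holds for all $x\in X$.

The set $F':=\{(x,t)\colon t\in F_x'\}$ is measurable in $X\times[0,1)$, since it is defined by countably many measurable conditions. By \eqref{eq:Y} and \eqref{eq:gain}, its measure is at least $a+a/240$. The function $(x,t)\mapsto f(\theta(t)x)$ has the same distribution as $f$. Integrating \eqref{eq:cost} over $x$, we conclude that
\[
\omega\Big(\frac{241}{240}\,a\Big)\le\int_{F'}|f(\theta(t)x)|^2\,dt\,d\mu(x)\le(8A)^{2M}\int_F|f|^2\,d\mu .\qedhere
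\]
\end{proof}

Now let $0<a<3/4$, and let $n$ be the smallest integer with $(241/240)^na\ge3/4$. Since $\log(241/240)\ge1/241$ and $\log(1/a)>1/4$, we have
\[
n\,\le\,1+241\log(1/a)\,\le\,245\log(1/a).
\]
Applying Lemma~\ref{lem:growth} $n$ times and then the first inequality in \eqref{eq:large}, we obtain
\[
\omega(a)\,\ge\,(8A)^{-2Mn}\,\omega(3/4)\,\ge\,(8A)^{-2Mn}e^{-C_0M/4}\norm{f}_2^2\,\ge\,a^{C_1M}\norm{f}_2^2
\]
with $C_1:=C_0+490\log(8A)$. Together with \eqref{eq:large}, this proves \eqref{eq:goal}, and thus Theorem~\ref{thm:main} for $q=2$ with the constant $C_1$.

\subsection{The case $q<2$}

We return to an arbitrary homogeneous space $X$. Let $a=\mu(F)\in(0,1)$ and $\delta=1-a$, and let $f\neq0$. By the case $q=2$, the number
\[
Q:=\int_F|f|^q\,d\mu
\]
is positive.

Suppose first that $M\delta\le1/2$. From
\[
\norm{f}_\infty^2\le M\norm{f}_2^2\le M\norm{f}_\infty^{2-q}\norm{f}_q^q
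\]
we get $\norm{f}_\infty^q\le M\norm{f}_q^q$. Hence,
\[
Q\,\ge\,(1-M\delta)\norm{f}_q^q\,\ge\,e^{-2M\delta}\norm{f}_q^q\,\ge\,a^{2M}\norm{f}_q^q .
\]

Suppose now that $M\delta>1/2$. We put $\eta:=\min\{a,\delta\}/2$ and
\[
F^*:=\{x\in F\colon|f(x)|^q\le Q/\eta\}.
\]
Markov's inequality gives $\mu(F^*)\ge a-\eta\ge a^2$. By the case $q=2$,
\[
\norm{f}_2^2\,\le\,a^{-2C_1M}\int_{F^*}|f|^2\,d\mu\,\le\,a^{-2C_1M}\,Q\,(Q/\eta)^{2/q-1}.
\]
Using H\"older's inequality and $1\le\delta/\eta\le2/a$, we deduce that
\[
\int_{X\setminus F}|f|^q\,d\mu\,\le\,\delta^{1-q/2}\norm{f}_2^q\,\le\,a^{-qC_1M}(\delta/\eta)^{1-q/2}\,Q\,\le\,2\,a^{-2C_1M-1}\,Q .
\]
Finally, $a^{-3M}\ge e^{3M\delta}>3$, and so
\[
\norm{f}_q^q\,\le\,3\,a^{-2C_1M-1}\,Q\,\le\,a^{-(2C_1+4)M}\,Q .
\]
Theorem~\ref{thm:main} follows with $C=2C_1+4$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

For (i), we apply Theorem~\ref{thm:main} to $Pf$ and get
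\[
\norm{Pf}_2^2\,\le\,2\,\mu(F)^{-CM}\bigg(\int_F|f|^2\,d\mu+\norm{f-Pf}_2^2\bigg).
\]
It remains to add $\norm{f-Pf}_2^2$ to both sides.

For (ii), let $F=\{|f|\le s\norm{f}_2\}$. Then
\[
\mu(F)^{CM}\norm{f}_2^2\,\le\,\int_F|f|^2\,d\mu\,\le\,s^2\norm{f}_2^2,
\]
which is the claim. \qed

\section{Examples}\label{sec:ex}

We start with two applications.

\begin{example}[Spheres]
Let $X=S^d$ with $d\ge2$, and let $\Lambda$ be any finite set of non-negative integers. The space $V$ spanned by the spherical harmonics with degrees in $\Lambda$ is invariant under $SO(d+1)$ and has dimension
\[
M=\sum_{n\in\Lambda}\bigg(\binom{n+d}{d}-\binom{n+d-2}{d}\bigg).
\]
Theorem~\ref{thm:main} shows that every $f\in V$ keeps at least the fraction $e^{-2CM\mu(E)}$ of its energy outside any set $E$ with $\mu(E)\le1/2$. The constant depends neither on $d$ nor on the position of the degrees. The same statement holds for every finite sum of eigenspaces of the Laplace--Beltrami operator on a compact connected homogeneous Riemannian manifold, as one sees by taking for $G$ the identity component of the isometry group.
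\end{example}

\begin{example}[Spaces of holomorphic functions]
Let $\Omega\subset\C^n$ be a domain and let $w$ be a positive continuous weight on $\Omega$, both invariant under a compact connected subgroup $G$ of $U(n)$. The holomorphic functions in $L_2(\Omega,w)$ satisfy Assumption~A, and $K$ is the diagonal of the weighted Bergman kernel. If $E$ occupies at most a quarter of each orbit, then Theorem~\ref{thm:general} gives
\[
\int_\Omega|f|^2\,w\,\le\,\exp\bigg(C_0\int_EKw\bigg)\int_{\Omega\setminus E}|f|^2\,w
\]
whenever the exponent is finite. No curvature or doubling condition on the weight is needed.
\end{example}

Next, we show that Theorem~\ref{thm:main} is sharp in the whole range of its parameters.

\begin{example}\label{ex:su2}
Let $X=G=SU(2)$ and denote the first column of $g\in G$ by $(\alpha,\beta)$. The homogeneous polynomials of degree $M-1$ in $\alpha$ and $\beta$ form a left-invariant space $V$ of dimension $M$. Under the Haar measure, $|\alpha|^2$ is uniformly distributed on $[0,1]$. For $0<a\le1$, we take
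\[
f=\alpha^{M-1}\qquad\text{and}\qquad F=\{|\alpha|^2\le a\}.
\]
Then $\mu(F)=a$ and
\[
\int_F|f|^2\,d\mu=\int_0^as^{M-1}\,ds=\frac{a^M}{M}=\mu(F)^M\int_X|f|^2\,d\mu .
\]
Thus, the exponent $CM$ cannot be replaced by anything smaller than $M$, for any $M$ and any $\mu(F)\in(0,1)$. In particular, $a(E,V)\ge e^{M\mu(E)}$ for $E=X\setminus F$.
\end{example}

Finally, we comment on the hypotheses.

\begin{example}\label{ex:hyp}
Let $X=G=\T\times\Z/4\Z$, and let $V$ be the four-dimensional space of locally constant functions. The indicator function of a connected component $E$ belongs to $V$ and vanishes outside $E$, although $d_E=1/4$ and $\tau(E)=1$. So both theorems fail for disconnected groups.

Now let $\T$ act on $X=\R^2$ by rotations, and let $V$ be spanned by a nonzero continuous radial function with compact support $E$. Assumption~A holds and $\tau(E)=1$, but all functions in $V$ vanish outside $E$. Hence, the bound on $d_E$ cannot be dropped from Theorem~\ref{thm:general}.
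\end{example}

\begin{thebibliography}{99}

\bibitem{AR} G.~Alagic and A.~Russell, Uncertainty principles for compact groups, \emph{Illinois J. Math.} 52 (2008), 1315--1324.

\bibitem{AB} W.~O.~Amrein and A.~M.~Berthier, On support properties of $L^p$-functions and their Fourier transforms, \emph{J. Funct. Anal.} 24 (1977), 258--267.

\bibitem{Be} M.~Benedicks, On Fourier transforms of functions supported on sets of finite Lebesgue measure, \emph{J. Math. Anal. Appl.} 106 (1985), 180--183.

\bibitem{BP} M.~Bhowmik and S.~Pradhan, Uniqueness results for quasi-analytic functions on compact Lie groups and homogeneous spaces, arXiv:2606.04524.

\bibitem{DV} A.~Dicke and I.~Veseli\'c, Spherical Logvinenko--Sereda--Kovrijkine type inequality and null-controllability of the heat equation on the sphere, \emph{Arch. Math.} 123 (2024).

\bibitem{FS} G.~B.~Folland and A.~Sitaram, The uncertainty principle: a mathematical survey, \emph{J. Fourier Anal. Appl.} 3 (1997), 207--238.

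\bibitem{FM} N.~Fontes-Merz, A multidimensional version of Tur\'an's lemma, \emph{J. Approx. Theory} 140 (2006), 27--30.

\bibitem{Fr} R.~L.~Frank, Sharp inequalities for coherent states and their optimizers, \emph{Adv. Nonlinear Stud.} 23 (2023).

\bibitem{HJ} V.~Havin and B.~J\"oricke, \emph{The Uncertainty Principle in Harmonic Analysis}, Springer, Berlin, 1994.

\bibitem{Ho} J.~A.~Hogan, A qualitative uncertainty principle for unimodular groups of type~I, \emph{Trans. Amer. Math. Soc.} 340 (1993), 587--594.

\bibitem{IMW} A.~Iosevich, A.~Mayeli and E.~Wyman, Fourier uncertainty principles on Riemannian manifolds, arXiv:2411.09057.

\bibitem{Ja} P.~Jaming, Nazarov's uncertainty principles in higher dimension, \emph{J. Approx. Theory} 149 (2007), 30--41.

\bibitem{KNOT} A.~Kulikov, F.~Nicola, J.~Ortega-Cerd\`a and P.~Tilli, A monotonicity theorem for subharmonic functions on manifolds, arXiv:2212.14008.

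\bibitem{Ku} G.~Kutyniok, A weak qualitative uncertainty principle for compact groups, \emph{Illinois J. Math.} 47 (2003), 709--724.

\bibitem{Na1} F.~L.~Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, \emph{Algebra i Analiz} 5 (1993), no.~4, 3--66; English translation in \emph{St. Petersburg Math. J.} 5 (1994), 663--717.

\bibitem{Na2} F.~L.~Nazarov, Complete version of Tur\'an's lemma for trigonometric polynomials on the unit circumference, in: \emph{Complex Analysis, Operators, and Related Topics}, Oper. Theory Adv. Appl. 113, Birkh\"auser, Basel, 2000, 239--246.

\bibitem{NNS} F.~Nazarov, A.~Nishry and M.~Sodin, Log-integrability of Rademacher Fourier series, with applications to random analytic functions, \emph{St. Petersburg Math. J.} 25 (2014), 467--494.

\bibitem{PS} J.~F.~Price and A.~Sitaram, Local uncertainty inequalities for compact groups, \emph{Proc. Amer. Math. Soc.} 103 (1988), 441--447.

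\end{thebibliography}

\end{document}
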